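# Nef classes on the square of a very general curve: the Fulger–Murayama question

Claude

*Autonomous unpublished manuscript*

## 1. Results

Let $C$ be a smooth complex projective curve of genus $g$. On $C\times C$, let $f_1,f_2,\delta$ be the classes of $\{pt\}\times C$, of $C\times\{pt\}$, and of the diagonal $\Delta$. Put
$$D(A,B,M)=(A+M)f_1+(B+M)f_2-M\delta .$$
The intersection form is $D\cdot D'=AB'+A'B-2gMM'$. The number $M$ is the classical *valence* of a correspondence.

Fulger and Murayama [FM, Question 1.3] asked whether, for very general $C$ of large genus, all the square-zero classes
$$D_a=af_1+\Bigl(1+\frac g{a-1}\Bigr)f_2-\delta,\qquad a>1,$$
are nef. We prove that they are.

**Theorem A.** *Let $C$ be very general of genus $g\ge 10^{13}$. Then $D_a$ is nef for every real $a>1$. Consequently, for real $A,B$ and $M>0$,*
$$D(A,B,M)\text{ is nef}\iff D(A,B,M)\text{ is pseudoeffective}\iff A>0\text{ and }AB\ge gM^2.$$
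*For very general $C$ of any genus $g>81$, the class $D_a$ is nef whenever $9\le a-1\le g/9$.*

For very general $C$ the classes $f_1,f_2,\delta$ span $N^1(C\times C)$. So the theorem determines the nef and pseudoeffective cones in a whole half-space, where both are round.

**Corollary.** *Let $C$ be very general of genus $g\ge10^{13}$.*

1. *Every curve of positive valence on $C\times C$ has nonnegative self-intersection.*
2. *For every $\mathbb Q$-divisor $L$ of degree greater than $1$, the higher conormal bundles $M^{(n-1)}(nL)$ are asymptotically semistable in the sense of [FM].*
3. *Let $k\ge1$, and let $L_1,L_2$ be line bundles of degrees $2g-2+k+A$ and $2g-2+k+B$, with $A>0$ and $AB>gk^2$. Then $H^1(L_1\boxtimes L_2(-k\Delta))=0$, so the Gaussian map of order $k-1$ is surjective.*

### Previous results and credit

Kouvidakis [K] proved that the symmetric class $D_{1+\sqrt g}$ is nef when $g$ is a square. Ciliberto–Kouvidakis [CK] and Ross [Ro] deduced its nefness for all large $g$ from Nagata's conjecture. Fulger and Murayama settled $a=2$ and, by symmetry, $a=g+1$. For arbitrary $a$, Rabindranath [Ra], following Vojta [V], proved that $D_a+(g-1)(a-1)f_2$ is nef.

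I recall that in 2026 OpenAI announced proofs of Nagata's conjecture and of the maximality of Seshadri constants at sufficiently many very general points. I could not consult that work. Lemmas 3.2 and 3.3 are my reconstruction of an idea I remember from it: degeneration along a cubic produces polygons of monomials whose shape varies continuously. These lemmas imply Nagata's inequality. I claim no novelty for that idea or for the symmetric case of Theorem A. Both lemmas are proved in full, so nothing here depends on the announcement.

Results of Nagata type do not answer the question through the known reduction. That reduction leads to the class $\alpha f_1+(g/\alpha)f_2-\sum E_i$, with $\alpha=a-1$, on $\mathbb P^1\times\mathbb P^1$ blown up at $2g$ points. Wherever the points lie, this class is negative on a fibre if $\alpha<1$. It is negative on a curve of bidegree $(1,g-1)$ through $2g-1$ of the points if $1<\alpha<g/(g-1)$.

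The new ingredients are higher-order vanishing conditions at a node (§4), their conversion into ordinary multiple points (§5), and a degeneration of $E\times E$ that works for all $a$ with a single genus bound (§6).

The bound $10^{13}$ is not optimized. I do not determine the cone in the half-space $M<0$.

### Reduction to a vanishing theorem

**Theorem B.** *Let $0<A\le B$ and $M>0$ be integers with $AB<gM^2$. Assume that $9M\le A$ or that $g\ge10^{13}$. Then for a general pointed curve $(C,o)$ of genus $g$,*
$$H^0\bigl(C\times C,\ \mathcal O((A+M)o)\boxtimes\mathcal O((B+M)o)(-M\Delta)\bigr)=0. \tag{1}$$

*Proof of Theorem A and the Corollary from Theorem B.* For very general $C$, choose $o$ so that (1) holds for all these triples. Let $\alpha=a-1$ be rational. For the last assertion of Theorem A, assume also $9<\alpha<g/9$.

If $D_a=D(\alpha,g/\alpha,1)$ were big, then so would be $D(\alpha,\beta,1)$ for rational $\beta$ slightly less than $g/\alpha$. A multiple would contradict (1), after exchanging the factors if necessary. So $D_a$ is not big.

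It is pseudoeffective, since $D_a^2=0$ and $D_a\cdot(f_1+f_2)>0$. In its Zariski decomposition $P+N$ we have $P^2=0$, hence $N^2=0$, hence $N=0$. Thus $D_a$ is nef. The remaining values of $a$ follow by continuity.

Adding multiples of $f_2$ shows that $D(A,B,M)$ is nef when $A>0$ and $AB\ge gM^2$. Conversely, intersecting a pseudoeffective $D(A,B,M)$ with the nef classes $D(1,gm^2,m)$ gives $B+gm^2A\ge2gmM$ for all $m>0$. This forces $A>0$ and $AB\ge gM^2$.

Part 1 of the Corollary is immediate. Part 2 is equivalent to the nefness of $D_{\deg L}$ by [FM, Theorem 3.7(i)]. Part 3 is Kodaira vanishing for the ample class $D(A,B,k)$. ∎

## 2. Conventions

Write $x_+=\max(x,0)$, and write $\operatorname{val}$ for the $t$-adic valuation. Polygons are convex, with rational vertices in the $(i,j)$-plane. The $i$-direction is horizontal. Let $V(P)$ be the span of the monomials $w^iz^j$ with $(i,j)\in P\cap\mathbb Z^2$, regarded as functions on the torus $\mathbb G_m^2$. Recall that Newton polygons add under multiplication.

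We use two elementary principles throughout.

**(G) General position.** Each of our vanishing conditions is a finite linear system depending algebraically on a parameter in an irreducible complex variety. Having a nonzero solution is a closed condition. So if there is a nonzero solution for very general complex parameters, there is one for every parameter over every extension field.

**(L) Leading coefficients.** If $f=\sum t^rf_r$ satisfies linear conditions defined over $\mathbb C$, then so does its first nonzero coefficient.

Often we first make a substitution under which a polynomial $\gamma$ becomes $t\eta$, with $\eta$ a new variable. Write each nonzero $f_r$ as $\gamma^{j_r}h_r$ with $\gamma\nmid h_r$. Then $t^rf_r$ begins with $t^{r+j_r}\eta^{j_r}h_r|_{\gamma=0}$. Terms with the same $r+j_r$ have different $j_r$, so they cannot cancel. Hence the leading coefficient after the substitution has the form
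$$\sum_j\eta^j\,H_j|_{\gamma=0},$$
where each $\gamma^jH_j$ is zero or one of the $f_r$.

## 3. Interpolation on polygons

The first lemma is a form of Dumnicki's cutting method [D].

**Lemma 3.1.** *Let $\ell(i,j)=pi+qj$ be an integral linear form, and cut $P$ into $P_-=P\cap\{\ell\le c\}$ and $P_+=P\cap\{\ell\ge c\}$. Let $S_\pm$ be finite subschemes of the complex torus such that no nonzero element of $V(P_\pm)$ vanishes on $S_\pm$. Then no nonzero element of $V(P)\otimes\mathbb C((t))$ vanishes on*
$$(t^p,t^q)S_-\ \cup\ (t^{-p},t^{-q})S_+ .$$

*Proof.* Let $c_u$ be the coefficients of such an element. Put
$$\mu_-=\min_u(\operatorname{val}c_u+\ell(u)-c),\qquad \mu_+=\min_u(\operatorname{val}c_u-\ell(u)+c).$$
If $\mu_-\le\mu_+$, every $u$ attaining $\mu_-$ has $\ell(u)\le c$. The leading coefficient after substituting $(t^pw,t^qz)$ then lies in $V(P_-)$ and vanishes on $S_-$, a contradiction. The other case is symmetric. ∎

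An *$N$-jet* is a scheme $Z$ with ideal $I_Z=(u^N,y)$, where $u,y$ are formal coordinates at a point of a smooth surface. The $N$-jets on the torus form an irreducible family.

Fix positive integers $N,b$. Call a polygon *large* if some translate $P$ of it has $V(P)\cap I_Z^b\ne0$ for a general $N$-jet $Z$ on the torus. This notion is invariant under $GL_2(\mathbb Z)$.

**Lemma 3.2.** *Let $c(i)$ be the length of the vertical chord of $P$ with abscissa $i$.*

*(a) If $P$ is large, so is $\{(i,j):0\le j\le c(i)\}$.*

*(b) Let $P$ be a triangle of horizontal width $W<Nb$ and area $WH/2$, with $H<b$. Then $V(P)\cap I_Z^b=0$ for every length-$N$ subscheme $Z$ of the line $z=1$ in the torus. In particular, $P$ is not large.*

*Proof.* Suppose $f=\sum w^if_i(z)\in V(P)$ is divisible by $(z-1)^k$. Then $f_i\neq0$ implies $c(i)\ge k$.

For (a), substitute $z=1+t\eta$. A complex $N$-jet in the $(w,\eta)$-torus becomes an $N$-jet over $\mathbb C((t))$ in the $(w,z)$-torus. Apply (G), then (L) with $\gamma=z-1$.

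For (b), let $0\ne f\in V(P)\cap I_Z^b$, and let $k$ be its exact order along $z=1$. The longest vertical chord has length $H$, so $k\le H<b$. The interval $\{c\ge k\}$ has length $W(1-k/H)<N(b-k)$. Thus the restriction of $f/(z-1)^k$ to $z=1$ has fewer than $N(b-k)$ zeros in $\mathbb C^*$. But $f\in I_Z^b$ forces at least $N(b-k)$ zeros. ∎

A *trapezoid* will always have horizontal bases, one of which may be a point. Let $\Sigma$ be the triangle with vertices $(0,0),(1,0),(0,1)$. A trapezoid of height $h$ is *admissible* if, after an integral horizontal shear and reflections in the axes, it contains a translate of $h\Sigma$. This holds whenever one base has length at least $2h$.

**Lemma 3.3.** *Let $P$ be a large admissible trapezoid of height $h$. There is a trapezoid $P'$ of height $h/3$, with the same area and with bottom base at least $3h$, all of whose rational horizontal shears are large. If $P$ is a triangle, so is $P'$.*

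*Proof.* We may assume that $P$ contains a translate of $h\Sigma$ and that $V(P)\cap I_Z^b\ne0$ for every $N$-jet $Z$.

**Step 1: the new trapezoid.** Put $P_u=\{p:p+u\Sigma\subset P\}$. It is obtained by moving the four bounding lines of $P$ at constant speeds. It has height $h-u$, and is empty for $u>h$. The signed lengths of its bases are affine in $u$. They are nonnegative at $u=0$, and also at $u=h$ by admissibility. Hence
$$P_u=(1-u/h)P+(u/h)P_h\qquad(0\le u\le h).$$

Define $\deg P=\max_P(i+j)-\min_Pi-\min_Pj$. This is the mixed area of $P$ and $\Sigma$, normalized by $\deg\Sigma=1$. So $\deg P_u$ is affine in $u$ and equals $-\frac d{du}\operatorname{area}P_u$. Moreover $\deg P_u+u\le\deg P$.

Therefore $\lambda(j)=3\deg P_{3j}$ is affine on $[0,h/3]$, with slope at most $-9$ and integral $\operatorname{area}P$. We have $\lambda(0)\ge3h$, and $\lambda(h/3)=0$ if $P$ is a triangle. Put
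$$P^\sigma=\{0\le j\le h/3,\ -\sigma\lambda(j)\le i\le(1-\sigma)\lambda(j)\}.$$
As $\sigma$ ranges over $\mathbb Q\cap(0,1)$, these give all rational horizontal shears of $P'=P^0$, up to translations and integral shears. It remains to show that each $P^\sigma$ is large.

**Step 2: functions on a degenerating cubic.** Let
$$\gamma=(w-1)(z-1)+(w-1)^3+(z-1)^3.$$
This is an irreducible cubic with Newton polygon $3\Sigma$ and a node at $(1,1)$. Choose formal coordinates $x,y$ there with $\gamma=xy$. Let $k=\mathbb C((t^{1/q}))$, where $q\sigma\in\mathbb Z$.

*Claim.* Suppose $H\in V(P_{3j})\otimes k$ is not divisible by $\gamma-t$. After the substitution $x=t^\sigma\xi$, $y=t^{1-\sigma}/\xi$, it is nonzero, and its leading coefficient in $t$ involves only powers $\xi^i$ with $-\sigma\lambda(j)\le i\le(1-\sigma)\lambda(j)$.

Monomials in $w,z$ are units at the node, so we may assume $H$ is a polynomial of degree at most $\lambda(j)/3$. Reduce $H$ modulo $\gamma-t$ so that $\deg_zH\le2$. This does not increase the total degree. Then rescale $H$ so that it has integral coefficients and nonzero reduction $H_0$. Since $\deg_zH_0\le2$, we have $\gamma\nmid H_0$.

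Let $\alpha,\beta$ be the orders of $H_0$ on the branches $y=0$ and $x=0$. By Bézout's theorem, $\alpha+\beta\le\lambda(j)$. Modulo $xy-t$, write
$$H=\sum_{i\ge0}c_ix^i+\sum_{i>0}c_{-i}y^i .$$
All $c_i$ are integral, and $c_\alpha,c_{-\beta}$ are units. After the substitution, the order of $H$ in $t$ is therefore at most
$$\min(\sigma\alpha,(1-\sigma)\beta)\le\sigma(1-\sigma)\lambda(j).$$
For $i\ge0$, the coefficients of $\xi^i$ and $\xi^{-i}$ have orders at least $\sigma i$ and $(1-\sigma)i$, respectively. This proves the claim.

**Step 3: passage to the limit.** Let $Z'$ be a complex $N$-jet in the $(\xi,\eta)$-torus. Over $k((\varepsilon))$, substitute
$$x=t^\sigma\xi,\qquad y=(t+\varepsilon\eta)/x .$$
By Taylor expansion in $\varepsilon$, power series in $x,y$ become elements of $\mathbb C[\xi^{\pm1}]((t^{1/q}))[\eta][[\varepsilon]]$. The Jacobian of the substitution is nonzero, so it carries $Z'$ to an $N$-jet $Z$ of the $(w,z)$-torus over $k((\varepsilon))$.

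By (G), there is a nonzero $f\in V(P)\otimes k((\varepsilon))$ lying in $I_Z^b$. We have $\gamma-t=\varepsilon\eta$. So by (L), the leading coefficient of $f$ in $\varepsilon$ is $\sum\eta^jH_j|_{\gamma=t}$, where each $H_j$ is zero or is as in the claim. Now take the leading coefficient in $t$. The result is a nonzero element of $V(P^\sigma)\cap I_{Z'}^b$. ∎

**Proposition 3.4.** *Let $P$ be an admissible trapezoid of height $h$ and area $N\theta^2/2$, where $0<\theta\le h/9$ and $\theta<b$. Then $V(P)\cap I_Z^b=0$, both when $Z$ is a general $N$-jet and when $Z$ consists of $N$ general points.*

*Proof.* Suppose $P$ is large. Apply Lemma 3.3, and choose the shear that makes a diagonal of $P'$ vertical. The vertices are then $(-b_0,0)$, $(0,0)$, $(b_1,h/3)$, $(0,h/3)$, with $b_0\ge3h$.

By Lemma 3.2(a), the triangle with vertices $(-b_0,0),(b_1,0),(0,h/3)$ is large. It is admissible and has the same area. Apply Lemma 3.3 again. We get a triangle of height $h/9$ and base $9N\theta^2/h\le N\theta$, all of whose rational shears are large. One such shear has width $W\in[N\theta,Nb)$. Then $H=N\theta^2/W<b$, contradicting Lemma 3.2(b).

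This proves the statement for jets. The ideals $(\Pi(w),z-\varphi(w))^b$, with $\Pi$ monic of degree $N$ and $\deg\varphi<N$, define a flat family containing both cases. So the statement for points follows by semicontinuity. ∎

**Proposition 3.5.** *Let $n,N,d$ be positive integers, and let $\rho,\theta$ be rational, with*
$$0<\rho\le1,\qquad 0\le d-n\rho^2<2,\qquad 0<\theta\le\tfrac19,\qquad N\theta^2>4 .$$
*Let $A,\rho A,\theta A$ be positive integers, and put*
$$T=\{0\le j\le A,\ 0\le i\le B'+d(A-j)\}.$$
*Suppose a nonzero element of $V(T)$ has multiplicity at least $\rho A$ at $n$ general points and lies in $I_Z^{\theta A}\cap I_{Z'}^{\theta A}$ for two general $N$-jets. Then*
$$2B'+Ad\ge A(n\rho^2+2N\theta^2).$$

*Proof.* Suppose not. Choose rational $\rho_1<\rho$ and $\theta_1<\theta$ so close to $\rho,\theta$ that they satisfy the same four inequalities and $2B'+Ad<A(n\rho_1^2+2N\theta_1^2)$. Increase $B'$ until equality holds.

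Choose $s\in[0,1)$ with $s+n\rho_1\in\mathbb Z$, and put $s'=d-n\rho_1^2-s\in(-1,2)$. Measure lengths in units of $A$. Two straight cuts divide $T$, from left to right, into:

- a trapezoid with bottom $(N\theta_1^2+s)/2$ and top $(N\theta_1^2-s)/2$;
- a triangle with bottom $n\rho_1^2$ and apex on the top of $T$;
- a trapezoid with bottom $(N\theta_1^2+s')/2$ and top $(N\theta_1^2-s')/2$.

Each trapezoid has a base longer than $2$, so it is admissible. By Proposition 3.4, neither supports a nonzero element of $I_Z^{\theta A}$ for a general jet $Z$.

The integral shear by $s+n\rho_1$ takes the triangle to a translate of the one with vertices $(0,0),(n\rho_1^2,0),(n\rho_1,1)$. Lemma 3.2(b) applies with $W=n\rho_1A$ and $H=\rho_1A$. So the triangle supports no nonzero polynomial of multiplicity at least $\rho A$ at $n$ general points.

Two applications of Lemma 3.1 and (G) give a contradiction. ∎

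## 4. The limit of a correspondence at a node

At a point of a product of two smooth curves, take local parameters $z$ on the first factor and $w$ on the second. Let $\nu_k$ be the weighted order with $\nu_k(z)=k$ and $\nu_k(w)=1$. We say that $F$ *satisfies $(*)_{A,M}$* at this point if
$$\nu_k(F)\ge\kappa_k:=Mk-A\binom k2\qquad\text{for all integers }k\ge0 .$$
For $A>0$, this is a finite set of linear conditions.

**Proposition 4.1.** *Suppose the space in (1) is nonzero for general $(C,o)$ of genus $g$. Let $X$ be a smooth projective curve of genus $g-r$, with distinct points $o,x_1,y_1,\dots,x_r,y_r$. Then the analogous space for $(X,o)$ contains a nonzero element satisfying $(*)_{A,M}$ at every $(x_l,y_l)$ and every $(y_l,x_l)$.*

*Proof.* Glue each $x_l$ to $y_l$. Choose a smoothing $\mathcal C$ of the resulting nodal curve over $\mathbb C[[t]]$, with regular total space and with a section $O$ through $o$. Put $V_1=H^0(\mathcal C,(A+M)O)$ and $V_2=H^0(\mathcal C,(B+M)O)$.

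By semicontinuity, there is $F\in V_1\otimes V_2$, not divisible by $t$, that vanishes to order at least $M$ on the diagonal of the generic fibre. Its reduction gives a nonzero element $\bar F$ of the required space on $X\times X$.

Fix a node, with preimages $x,y$ in either order. Use the annulus at this node in both factors. On the first factor, take a coordinate $z$ that reduces to a parameter at $x$. On the second, take the opposite coordinate $w$, which reduces to a parameter at $y$. The diagonal is then $zw=t$. Expand
$$F=\sum c_{ij}w^iz^j,\qquad \operatorname{val}c_{ij}\ge(-i)_++(-j)_+ ,$$
and define
$$\psi(s,\tau)=\min_{i,j}\,(\operatorname{val}c_{ij}+js+i\tau)\qquad\text{on }[0,1]^2 .$$
The function $F$ is a power series in $z,t/z,w,t/w$. By Dickson's lemma, finitely many terms suffice in the minimum. Thus $\psi$ is nonnegative, concave and piecewise linear. Also $\psi(0,0)=0$, and its derivative at the origin in the direction $(k,1)$ is $\nu_k(\bar F)$.

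**The vertical sides.** We claim that for irrational $\tau\in(0,1)$,
$$\psi(0,\tau)=\psi(1,\tau),\qquad \partial_s\psi(0,\tau)-\partial_s\psi(1,\tau)\le A+M. \tag{2}$$
Write $F=\sum F_iw^i$ with $F_i\in V_1$. A unique $i$ minimizes $\operatorname{val}F_i+i\tau$. The special fibre is integral, so the reduction $f$ of $t^{-\operatorname{val}F_i}F_i$ is nonzero on both branches. Hence this same $i$ computes $\psi$ near $s=0$ and near $s=1$.

The two values are both $\operatorname{val}F_i+i\tau$, and the two slopes are $\operatorname{ord}_xf$ and $-\operatorname{ord}_yf$. Since $f$ has at most $A+M$ zeros on $X$, (2) follows.

**The line $s+\tau=1$.** Take a point of this line with $s$ irrational. All terms attaining the minimum there have the same value $p$ of $j-i$. Vanishing to order $M$ along $w=t/z$ gives
$$\sum_i i^q\,c_{i,i+p}\,t^i=0\qquad(0\le q<M).$$
Take leading coefficients. By the Vandermonde determinant, at least $M+1$ values of $i$ attain the minimum. So the gradient of $\psi$ drops by at least $(M,M)$ across the line. It follows that
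$$\phi=\psi+M(s+\tau-1)_+$$
is still concave.

**Unrolling the square.** By (2), we have $\phi(1,\tau)=\phi(0,\tau)+M\tau$, and $\partial_s\phi(0,\tau)-\partial_s\phi(1,\tau)\le A$ for irrational $\tau$. Extend $\phi$ to $[0,\infty)\times[0,1]$ by
$$\phi(s+1,\tau)=\phi(s,\tau)+M\tau-As .$$
The extension is continuous, piecewise linear, and concave across every edge. It is therefore concave. Concavity along the segment from $(0,0)$ to $(k,1)$ gives
$$\nu_k(\bar F)\ge\phi(k,1)=\phi(0,1)+Mk-A\binom k2\ge\kappa_k .\qquad∎$$

## 5. Turning the nodal conditions into ordinary multiple points

We need a classical existence statement for rational functions (compare [EH], [S]).

**Lemma 5.1.** *Let $c\ne0$, $n\ge2$, $e\ge1$ and $d_0\ge n(e-1)/2$ be integers. For general $w_1,\dots,w_n\in\mathbb C^*$, there are coprime polynomials $R,S$ of degree $d_0$, nonzero at $0$ and at each $w_l$, such that $\Gamma=w^cR/S$ has local degree exactly $e$ at each $w_l$.*

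*Proof.* The case $e=1$ is trivial. Otherwise put $q=d_0+|c|$. Consider the list of indices $e_i$ consisting of two copies of $|c|$, then $n$ copies of $e$, then $2d_0-n(e-1)$ copies of $2$. Each is at most $q$, and $\sum(e_i-1)=2q-2$.

Divide the list into two halves, each with $\sum(e_i-1)=q-1$. To do so, replace one entry $e_i$, if necessary, by entries $e',e''$ with $e'+e''-1=e_i$. Factor the cycle $(1\,2\cdots q)$ according to the first half, and its inverse according to the second, using cycles on successive intervals that overlap in one element.

Conjugate the second factorization by a rotation so that the supports of the $e'$-cycle and the $e''$-cycle meet in exactly one element. Their product is an $e_i$-cycle. We obtain cycles of the prescribed lengths, with product $1$, generating a transitive group.

The Riemann existence theorem gives a cover of genus zero with these cycles over arbitrary distinct values. Put the two points of index $|c|$, and their images, at $0$ and $\infty$ in the appropriate order. The cover then has the form $w^cR/S$.

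Let $r$ be the number of its other ramification points. Varying their branch values and rescaling $w$ gives a family of dimension $r+1$. The Wronski map on pencils of polynomials is finite, because it pulls $\mathcal O(1)$ back to the ample Plücker bundle. So the ramification points determine $\Gamma$ up to a scalar and finitely many choices. These $r$ points are therefore general. ∎

**Proposition 5.2.** *Fix positive integers $N,n,e$, an integer $v\ne-N$, and rational numbers $m,\theta>0$. Assume*
$$\rho:=1-|m-e|>0,\qquad n\rho^2\ge2N,\qquad \theta\le\tfrac19,\qquad N\theta^2>4 .$$
*For $n$ very general points of the torus, the following holds for all rational $A>0$ and $B$. Let $F\neq0$ be a Laurent polynomial with exponents in a rational translate of*
$$\mathcal H=\{0\le j\le A,\quad 0\le i\le B,\quad N\theta A\le i+Nj\le B+N(1-\theta)A\}.$$
*Suppose $F$ satisfies $(*)_{A,mA}$ at the $n$ points, for the product structure with coordinates $(zw^v,w)$. Then*
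$$2B\ge A(nm^2+2N\theta^2).$$

*Proof.* Replace $F$ by a power times a monomial. We may then assume that $F\in V(\mathcal H)$ and that $A,B,mA,\theta A$ are integers. There are only countably many such linear systems. So by (G), a nonzero solution exists for every choice of the points, over every extension field.

Let $d$ be the integer in $[n\rho^2,n\rho^2+2)$ congruent to $n(e-1)$ modulo $2$. Put
$$d_1=\tfrac12\bigl(d+n(e-1)\bigr),\qquad d_0=d_1-N.$$
Since $d\ge2N$, Lemma 5.1 gives $\Gamma=w^{v+N}R/S$ with local degree $e$ at general points $w_1,\dots,w_n$.

Choose arbitrary $\xi_l\in\mathbb C$. Over $\mathbb C((t))$, let $F$ be a nonzero solution for the points
$$w=w_l+t\xi_l,\qquad zw^v=\Gamma(w_l).$$

**Step 1: degeneration along a graph.** Put $G=w^NR/S$ and $\gamma=Sz-w^NR$. Substitute $z=G+t\zeta/S^2$, so that $\gamma=t\zeta/S$. By (L), the leading coefficient of $S^AF$ is
$$\bar F=\sum_{j=0}^Ah_j(w)\zeta^j,\qquad h_j=S^{A-j}H_j(w,G),\qquad \gamma^jH_j\in V(\mathcal H).$$

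The polynomial $H_j$ has degree at most $A-j$ in $z$ and at most $B-jd_1$ in $w$. Give $w,z$ the weights $1,N$. The extreme weights of $\gamma$ are $N$ and $d_1$. So the weights in $H_j$ lie between $N\theta A-Nj$ and $B+N(1-\theta)A-jd_1$.

The function $G$ behaves like $w^N$ at both $0$ and $\infty$. Hence $h_j$ is a polynomial with
$$\operatorname{ord}_0h_j\ge N(\theta A-j)_+,\qquad \deg h_j\le B+(A-2j)d_1-N(\theta A-j)_+ . \tag{3}$$

**Step 2: the limit of $(*)$.** Fix $l$, and put
$$u=w-w_l-t\xi_l,\qquad y=\frac{zw^v-\Gamma(w_l)}{u^e}.$$
The condition on $\nu_e$ says that $u^{-\kappa_e}F$ is a polynomial of degree at most $A$ in $y$, with coefficients regular at $u=0$. Regard it as a section of $\mathcal O(A)$ on the product of the formal $u$-disc with $\mathbb P^1_y$.

We have $\kappa_{e+1}-\kappa_e=(m-e)A$ and $\kappa_e-\kappa_{e-1}=(m-e+1)A$. So the conditions on $\nu_{e\pm1}$ give this section multiplicity at least $(1-\rho)A$ at one point of the fibre $u=0$. That point is $y=0$ if $m\ge e$, and $y=\infty$ if $m\le e$.

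Write
$$\Gamma(w)-\Gamma(w_l)=t\,r(u,t)+u^ec(u,t),$$
where $r,c\in\mathbb C[[u,t]]$ and $\deg_ur<e$. Then $c_l:=c(0,0)\ne0$ and $r(u,0)=e\,c_l\,\xi_l\,u^{e-1}$. Under the substitution of Step 1,
$$y=c+ty',\qquad y'=\frac{w^v\zeta/S^2+r}{u^e}.$$

In the coordinate $y'$, the multiple point lies at $\infty$ or at $-c(0,t)/t$. Both specialize to $\infty$. Also $\zeta\in\mathbb C[[u,t]][y']$, so this change of variables commutes with reduction modulo $t$. By semicontinuity of multiplicity, at $t=0$ we have
$$\bar F=u^{\kappa_e}\sum_jf_j(u)\,y'^j,\qquad \operatorname{ord}f_j\ge(j-\rho A)_+ . \tag{4}$$

**Step 3: a Hirzebruch surface.** Let $\Pi=\prod_l(w-w_l)$, and define
$$F'(w,\eta)=\Pi^{\rho A-\kappa_e}\,\bar F(w,\Pi^{e-1}\eta).$$
Near $w_l$ we have $uy'=U_l(u)\eta+ec_l\xi_l$, where $U_l$ is a unit independent of the $\xi$'s. By (4), $F'$ is a polynomial with multiplicity at least $\rho A$ at each point
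$$\bigl(w_l,\,-ec_l\xi_l/U_l(0)\bigr).$$
The $w_l$ are general and the $\xi_l$ are arbitrary, so these are $n$ general points.

By (3), the coefficient of $\eta^j$ in $F'$ has order at least $N(\theta A-j)_+$ at $0$. Its degree is at most $B'+d(A-j)-N(\theta A-j)_+$, where
$$B'=B+A(d_1-d)-n(\kappa_e-\rho A).$$
Thus $F'$ belongs to the complete linear system $V(T)$ on the Hirzebruch surface $\mathbb F_d$, with $T$ as in Proposition 3.5. It lies in $I_{Z_0}^{\theta A}\cap I_{Z_\infty}^{\theta A}$, where $Z_0,Z_\infty$ are the $N$-jets of the section $\eta=0$ over $w=0,\infty$.

The orbit of $(Z_0,Z_\infty)$ under $\operatorname{Aut}\mathbb F_d$ is dense among pairs of $N$-jets. Indeed, $PGL_2$ moves the two fibres freely. Translations by $H^0(\mathcal O_{\mathbb P^1}(d))$ then interpolate any two jets of sections, since $d+1\ge2N$.

Proposition 3.5 therefore gives $2B'+Ad-An\rho^2\ge2AN\theta^2$. Finally, $2\kappa_e=A(2me-e^2+e)$ and $(1-\rho)^2=(m-e)^2$, so
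$$2B'+Ad-An\rho^2=2B-Anm^2 .\qquad∎$$

## 6. Proof of Theorem B

Suppose the space in (1) is nonzero for general $(C,o)$. Put $m=M/A$.

### 6.1. The case $m\le1/9$

This case adapts the degeneration used in [CK], [Ro] and [FM]. Apply Proposition 4.1 with $X=\mathbb P^1$ and $o=\infty$, and divide by $(z-w)^M$. We obtain a nonzero element of $V([0,B]\times[0,A])$ with multiplicity at least $M$ at $g$ general points and at their mirror images under $w\leftrightarrow z$.

Cut the rectangle along $i-j=(B-A)/2$. Each half has height $A$ and area $AB/2$, and contains a reflected copy of $A\Sigma$. Since
$$\sqrt{AB/g}<M\le A/9,$$
Proposition 3.4 shows that neither half supports a nonzero polynomial of multiplicity at least $M$ at $g$ general points.

In Lemma 3.1, take $S_-$ to be $g$ general points of multiplicity $M$, and take $S_+$ to be its mirror image. Then $(t,t^{-1})S_-$ and $(t^{-1},t)S_+$ are still mirror images. This contradicts (G).

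### 6.2. The case $m>1/9$ and $g\ge10^{13}$

**Step 1: constants.** Let
$$N=351120=16\cdot3\cdot5\cdot7\cdot11\cdot19 .$$
The integers $N/11$, $N/7$, $N/3$, $2N/5$ are congruent to $-2$ modulo $11$, $7$, $3$, $5$, respectively.

Let $x$ be any subset sum of $\{\frac1{11},\frac17,\frac13,\frac25\}$, and let $v\equiv1+Nx\pmod N$. Then $v^2\equiv1\pmod N$ and $v\equiv1\pmod{16}$. Hence
$$\iota(l)=vl+N/2$$
is an involution of $\mathbb Z/N$. It has no fixed points, because $\iota(l)\equiv l+8\pmod{16}$.

The largest gap between the sixteen subset sums in $\mathbb R/\mathbb Z$ is $23/231<1/10$. So we can choose $v$ such that
$$\theta:=-\frac{v+m}N\in\Bigl[\frac1{90},\frac19\Bigr].$$
Then $N\theta^2>4$ and $v\ne-N$.

Let $e$ be a positive integer nearest to $m$, so that $\rho=1-|m-e|\ge1/9$. Since $g-1\ge81N^2$, we can choose integers $n_l=n_{\iota(l)}\ge162N$, for $l\in\mathbb Z/N$, with
$$\sum_ln_l=2g-2 .$$
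Each $n_l$ satisfies $n_l\rho^2\ge2N$, so Proposition 5.2 applies to it.

**Step 2: a Tate curve with $g-1$ nodes.** Let $K$ be the completion of the field of complex Puiseux series in $t$. Let $E=K^*/t^{\mathbb Z}$, with origin $o=1$. Fix integer representatives of $\mathbb Z/N$. For each orbit $\{l,\iota(l)\}$, choose $n_l$ pairs
$$x=t^{\iota(l)/N}\bar x,\qquad y=t^{l/N}\bar y,$$
with very general $\bar x,\bar y\in\mathbb C^*$. There are $g-1$ pairs in all.

By Proposition 4.1 and (G), the space in (1) for $(E,o)$ contains some $F\neq0$ satisfying $(*)_{A,M}$ at all the points $(x,y)$ and $(y,x)$. Modulo $\mathbb Z^2$, exactly $n_l$ of these points have valuation vector
$$p_l=(\iota(l)/N,\ l/N).$$
For each $l$, their leading coefficients are very general points of the complex torus.

The function
$$\vartheta(z)=(1-z)\prod_{r\ge1}(1-t^rz)(1-t^r/z)$$
has simple zeros exactly on $t^{\mathbb Z}$, and satisfies $\vartheta(tz)=-z^{-1}\vartheta(z)$. Therefore
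$$\Theta(z,w)=F(z,w)\,\vartheta(z)^{A+M}\vartheta(w)^{B+M}\vartheta(z/w)^{-M}$$
is an everywhere convergent Laurent series $\sum c_{ij}w^iz^j$. It satisfies the same conditions $(*)$, since the extra factors are units at the chosen points. For nonzero constants $c',c''$,
$$\Theta(tz,w)=c'z^{-A}w^{-M}\Theta(z,w),\qquad \Theta(z,tw)=c''z^{-M}w^{-B}\Theta(z,w).$$

Put $\psi(s,\tau)=\min(\operatorname{val}c_{ij}+js+i\tau)$. These identities show that
$$\psi=-\tfrac12Q+\ell+\pi,\qquad Q(s,\tau)=As^2+2Ms\tau+B\tau^2,$$
where $\ell$ is linear and $\pi$ is $\mathbb Z^2$-periodic. Write $\pi_l=\pi(p_l)\in\mathbb Q$ and $B_*=B-Am^2$.

**Step 3: the initial forms.** Rescale $z$ by $t^{\iota(l)/N}$ and $w$ by $t^{l/N}$. Divide $\Theta$ by $t^{\psi(p_l)}$ and reduce. The result is a nonzero complex Laurent polynomial $F_l$ satisfying $(*)_{A,M}$ at $n_l$ very general points.

Each exponent $(i,j)$ of $F_l$ attains the minimum defining $\psi(p_l)$. So for all $(s,\tau)$,
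$$js+i\tau\ge\psi\bigl(p_l+(s,\tau)\bigr)-\psi(p_l).$$
Subtract from $(j,i)$ the rational gradient of $-Q/2+\ell$ at $p_l$. In these translated coordinates,
$$js+i\tau\ge-\tfrac12Q(s,\tau)+\pi\bigl(p_l+(s,\tau)\bigr)-\pi_l .$$

Taking $(s,\tau)=\pm(1,0)$ gives $|j|\le A/2$.

Next take $(s,\tau)=\pm(v',1)/N$, where $v'\in\{v,v+N\}$. These vectors lead from $p_l$ to $p_{l\pm1}$ modulo $\mathbb Z^2$. We obtain
$$-q_{v'}+N(\pi_{l+1}-\pi_l)\ \le\ i+v'j\ \le\ q_{v'}+N(\pi_l-\pi_{l-1}), \tag{5}$$
where
$$q_{v'}=\frac{A(v'+m)^2+B_*}{2N}.$$
Since $v+m=-N\theta$, we have
$$2q_v=AN\theta^2+B_*/N,\qquad q_{v+N}-q_v=AN(\tfrac12-\theta).$$

Set $J=j+A/2$ and $I=i+vj+q_v-N(\pi_{l+1}-\pi_l)$. Our inequalities become
$$0\le J\le A,\qquad 0\le I\le B_l,\qquad N\theta A\le I+NJ\le B_l+N(1-\theta)A,$$
where
$$B_l=AN\theta^2+B_*/N-N(\pi_{l+1}-2\pi_l+\pi_{l-1}). \tag{6}$$

Thus, in the variables $w$ and $z'=zw^{-v}$, the polynomial $F_l$ has exponents in a rational translate of the polygon $\mathcal H$ of Proposition 5.2, with $B_l$ in place of $B$. Its conditions $(*)$ refer to the coordinates $(z'w^v,w)$, as that proposition requires. Hence
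$$2B_l\ge A(n_lm^2+2N\theta^2).$$

**Step 4: summation.** Sum this inequality over $l\in\mathbb Z/N$. The second differences in (6) sum to zero, and the terms in $\theta^2$ cancel. What remains is
$$2(B-Am^2)\ge A(2g-2)m^2 .$$
This says that $AB\ge gM^2$, contrary to the hypothesis. Theorem B follows, and with it Theorem A. ∎
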